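\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section} \numberwithin{theorem}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\C}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\pv}{\mathrm{p.v.}\!}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Nonlocal Lawson Cones]{A Gap Theorem for Nonlocal Lawson Cones and the Nonlocal Simon--Solomon Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1986 Simon and Solomon classified the minimal hypersurfaces which are asymptotic to an area minimizing quadratic cone. We prove the corresponding classification for minimizers of the fractional perimeter, for every order $s\in(0,1)$. We first show that every nonlocal Lawson cone is nondegenerate, and hence isolated up to rotations. We also prove that a smooth nonlocal minimal surface asymptotic to such a cone has the $O(p)\times O(q)$ symmetry of the cone, whether or not it is minimizing. In particular, nonlocal catenoids are surfaces of revolution.
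\end{abstract}
\maketitle

\section{Introduction}

Let $N\geq 3$, $s\in(0,1)$ and $W(x)=|x|^{-N-s}$. The $s$-perimeter of $E\subset\R^N$ in an open set $\Omega$ is
\begin{align*}
\Per_s(E;\Omega)&=L(E\cap\Omega,E^c)+L(E\setminus\Omega,\Omega\setminus E),\\
L(A,B)&=\int_A\int_B W(x-x')\,dx'\,dx .
\end{align*}
We call $E$ an \emph{entire minimizer} if, in every ball, it minimizes $\Per_s$ among the sets which agree with it outside that ball. Minimizers were introduced by Caffarelli, Roquejoffre and Savin \cite{CRS}. At their smooth boundary points the nonlocal mean curvature
$$H_E(x)=\pv\int_{\R^N}(\chi_{E^c}-\chi_E)(x')\,W(x-x')\,dx'$$
vanishes. Their singularities and their behaviour at infinity are modelled on cones.

The basic examples of such cones are due to D\'avila, del Pino and Wei \cite{DPW}. Write $x=(y,z)\in\R^p\times\R^q$, where $p\geq2$, $q\geq1$ and $p+q=N$. They proved that there is exactly one $\alpha=\alpha(p,q,s)>0$ for which the \emph{nonlocal Lawson cone}
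$$\C=\{|y|<\alpha|z|\}$$
satisfies $H_\C=0$ on $\Sigma:=\partial\C\setminus\{0\}$. For $p=q$ this is the Simons cone. They also studied the stability of $\C$. For $(p,q)=(2,1)$ and $s$ close to $1$ they constructed a nonlocal catenoid, which is a smooth surface of revolution asymptotic to $\C$.

For the classical area functional, the hypersurfaces modelled on quadratic cones are completely known. Simon and Solomon \cite{SS} showed that a minimal hypersurface asymptotic to a minimizing quadratic cone is a translate of the cone or of a leaf of the Hardt--Simon foliation \cite{HS}. Mazet \cite{Ma} treated the non-minimizing quadratic cones, and Schoen \cite{Sc} characterized the catenoid by its ends. The work on quadratic cones starts from the explicit list of their homogeneous Jacobi fields.

It is natural to ask whether this rigidity survives in the nonlocal setting. Here the aperture $\alpha$ is in general defined only implicitly, and the homogeneities of the Jacobi fields are the zeros, a priori complex, of infinitely many transcendental functions. To our knowledge it has not been decided, for general $s$, whether $\C$ is nondegenerate or even isolated. Our first result settles this.

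We fix $p,q,s$ once and for all. We write $\nu$ for the outer normal of $\C$ and $\Gamma=\Sigma\cap S^{N-1}$ for its link. The set obtained from $\C$ by moving each $x\in\Sigma$ to $x+u(x)\nu(x)$ is denoted by $\C_u$.

\begin{theorem}[Gap Theorem for Nonlocal Lawson Cones]\label{Thm:Gap}
There exist $k_0\in\N$ and $\e_0>0$ such that a cone $E$ with vertex at the origin is a rotation of $\C$ in each of the following cases:
\begin{enumerate}
\item $E=\C_u$ with $\|u\|_{C^{k_0}(\Gamma)}\leq\e_0$, and $H_E=0$ on $\partial E\setminus\{0\}$;
\item $E$ is an entire minimizer and $|(E\triangle\C)\cap B_1|\leq\e_0$.
\end{enumerate}
\end{theorem}

The proof also gives uniqueness of tangent cones.

\begin{corollary}\label{cor:tangent}
If $E$ minimizes $\Per_s$ in $B_1$ and $\C$ is a tangent cone of $E$ at the origin, then it is the only one.
\end{corollary}

We say that $E_j\to\C$ \emph{smoothly} if, in every annulus centred at the origin, $E_j$ agrees for large $j$ with a set $\C_{u_j}$, where $u_j\to0$ in $C^\infty$. A \emph{blow-down} of $E$ is an $L^1_{loc}$ limit of $R_j^{-1}E$ with $R_j\to\infty$.

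\begin{theorem}[Symmetry]\label{Thm:Sym}
Assume that either
\begin{enumerate}
\item $E$ is an open set with smooth boundary, $H_E=0$ on $\partial E$, and $R^{-1}E\to\C$ smoothly as $R\to\infty$; or
\item $E$ is an entire minimizer and $\C$ is one of its blow-downs.
\end{enumerate}
Then a translate of $E$ is invariant under $O(p)\times O(q)$.
\end{theorem}

No assumption is made on the topology of $E$ or on a rate of convergence, and in the first case no stability is assumed. For $q=1$ the theorem is a nonlocal form of the symmetry statement in Schoen's theorem. For minimizers we obtain a complete classification.

\begin{theorem}[Nonlocal Simon--Solomon Theorem]\label{Thm:Class}
Suppose that $\C$ is an entire minimizer. Then there are two $O(p)\times O(q)$-invariant entire minimizers $E_-\subsetneq\C\subsetneq E_+$ such that the entire minimizers having $\C$ as a blow-down are exactly
$$x_0+\C,\qquad x_0+\lambda E_+,\qquad x_0+\lambda E_-\qquad\qquad(x_0\in\R^N,\ \lambda>0).$$
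\end{theorem}

\begin{remark}
If $\C$ is not a minimizer, then it is not the blow-down of any minimizer. We do not determine for which $(p,q,s)$ the cone is minimizing. In the first case of Theorem \ref{Thm:Sym} we prove symmetry, but not uniqueness of the symmetric solution.
\end{remark}

The main new ingredient is Proposition \ref{Prop:roots}, which determines, for every $s$, the Jacobi fields of $\C$ with homogeneity between $0$ and $1$. A positivity property of Gegenbauer polynomials controls the complex homogeneities, and an identity for Bessel functions replaces the knowledge of $\alpha$.

The remaining steps adapt known methods. Normalizing by the symmetry group and then contradicting nondegeneracy is the scheme of Allard and Almgren \cite{AA}, used for Willmore tori in \cite{MN}. We select the scales as in the blow-up arguments of Serra \cite{Se}. Indicial roots of nonlocal operators are used in \cite{ACD}. Reflection is applied to quadratic cones in \cite{Ma} and to the nonlocal mean curvature in \cite{CFSW,CFMN}, and polarization is taken from \cite{BT}. The construction of $E_\pm$ follows \cite{HS}.

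Section \ref{Sec:Prel} collects the facts we need about minimizers and the Jacobi operator, and Section \ref{Sec:Jac} classifies the Jacobi fields. Theorem \ref{Thm:Gap} and Corollary \ref{cor:tangent} are proved in Section \ref{Sec:Gap}, Theorem \ref{Thm:Sym} in Section \ref{Sec:Sym}, and Theorem \ref{Thm:Class} in Section \ref{Sec:Class}.

\section{Preliminaries}\label{Sec:Prel}

We write $r=|x|$. Minimizers are considered up to null sets, and their boundary is the measure theoretic one. We use the following results.

\begin{itemize}
\item[(M1)] Minimizers in a ball exist for any exterior datum. They satisfy uniform volume density estimates on both sides at boundary points, and they are compact in $L^1_{loc}$. Tangent cones of minimizers and blow-downs of entire minimizers are minimizing cones \cite{CRS,FV}.
\item[(M2)] If minimizers in an open set converge in $L^1_{loc}$ to a set with smooth boundary there, then their boundaries converge locally in $C^\infty$ as graphs. This follows from the flatness theorem of \cite{CRS} and the higher regularity of \cite{BFV,FV}.
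\item[(M3)] If $E\subset F$ are minimizers in a ball and $\partial E\cap\partial F$ meets that open ball, then $E=F$ \cite{DSV}.
\end{itemize}

The Jacobi operator of $\C$ is $J=\mathcal L+a_0r^{-1-s}$, where
\begin{align*}
\mathcal L\varphi(x)&=\pv\int_\Sigma(\varphi(x')-\varphi(x))\,W(x-x')\,dx',\\
a_0r^{-1-s}&=\int_\Sigma(1-\nu(x)\cdot\nu(x'))\,W(x-x')\,dx'>0 .
\end{align*}
For $u\in C_c^\infty(\Sigma)$, the derivative of $H_{\C_{tu}}(x+tu\nu)$ at $t=0$ is $-2Ju(x)$. If $\C$ is a minimizer, then $\int_\Sigma uJu\leq0$. For both facts see \cite{DPW,FFMMM}.

In a chart of $\Sigma$, the kernel $W$ has an expansion in homogeneous terms at the diagonal. So $J$ is locally a classical elliptic pseudodifferential operator of order $1+s$ \cite[Chapter 7]{Ta}. In particular, for $w$ supported in a fixed compact set and $S\Subset S'\Subset\Sigma$,
\begin{equation}\label{eq:ell}
\|w\|_{H^{1+s}(S)}\leq C\big(\|Jw\|_{L^2(S')}+\|w\|_{L^1}\big).
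\end{equation}
We also use the interpolation inequality: for all $k\in\N$ and $\e\in(0,1)$ there is $k'$ such that
\begin{equation}\label{eq:int}
\|u\|_{C^k(S)}\leq C\|u\|_{L^1(S')}^{1-\e}\|u\|_{C^{k'}(S')}^{\e}.
\end{equation}

\begin{lemma}\label{Lem:exp}
Let $\eta\in C_c^\infty(\Sigma;[0,1])$ be radial, and let $S$ be a compact subset of the interior of $\{\eta=1\}$. Suppose that, in an open annulus containing the support of $\eta$, we have $E=\C_u$ and $H_E=0$, with $u$ smooth and small in $C^2$. Then for $x\in S$ and $\tilde x=x+u(x)\nu(x)$,
\begin{equation}\label{eq:exp}
\Big|J(\eta u)(x)+\int_{\R^N}(\chi_E-\chi_{\C_{\eta u}})(x')\,W(\tilde x-x')\,dx'\Big|\leq C\|\eta u\|_{C^2}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Put $w=\eta u$ and $\Phi_t(x)=x+tw(x)\nu(x)$. Let $n_t$ be the outer normal of $\C_{tw}$ times the Jacobian of $\Phi_t$. Since $\operatorname{div}(xW)=-sW$, the divergence theorem gives
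$$H_{\C_{tw}}(\Phi_t(x))=\frac2s\int_\Sigma\frac{(\Phi_t(x')-\Phi_t(x))\cdot n_t(x')}{|\Phi_t(x')-\Phi_t(x)|^{N+s}}\,dx' .$$
The vector $n_t(x')$ is orthogonal to the image of $D\Phi_t(x')$. Hence, in the numerator, we may replace $\Phi_t(x')-\Phi_t(x)$ by its second order Taylor remainder in a chart. It follows that the second $t$-derivative of the integrand is at most $C\|w\|_{C^2}^2|x-x'|^{2-N-s}$ near $x$. Elsewhere it is at most $C\|w\|^2_{C^2}(1+|x'|)^{-N-s}$. Both bounds are integrable on $\Sigma$, so
$$H_{\C_w}(\tilde x)=-2Jw(x)+O(\|w\|_{C^2}^2).$$
Finally, $0=H_E(\tilde x)=H_{\C_w}(\tilde x)-2\int(\chi_E-\chi_{\C_w})(x')W(\tilde x-x')\,dx'$.
\end{proof}

For every image $\C'$ of $\C$ under a rigid motion we have
\begin{equation}\label{eq:tube}
|\{x\in B_\rho:\dist(x,\partial\C')\leq h\}|\leq Ch\rho^{N-1}\qquad\text{for all }h,\rho>0 .
\end{equation}
Let $X$ be a Killing field of $\R^N$. We apply \eqref{eq:exp} to $\exp(\e X)\C$, divide by $\e$ and let $\e\to0$, using \eqref{eq:tube} near the vertex and at infinity. This gives
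\begin{equation}\label{eq:Kill}
J(X\cdot\nu)=0 .
\end{equation}

\section{Jacobi Fields on the Cone}\label{Sec:Jac}

We write the points of $\Sigma$ as $x=r(c_1\theta,c_2\vartheta)$, where $\theta\in S^{p-1}$, $\vartheta\in S^{q-1}$ and $c_1^2+c_2^2=1$. Then $\nu=(c_2\theta,-c_1\vartheta)$. Set
$$\mu=\frac{N+s}2,\qquad\sigma=\frac{N-2-s}{2}>0,\qquad \mathcal I=(1-N,1+s)=(-\sigma-\mu,-\sigma+\mu).$$
Let $Y=Y_k(\theta)Y_l(\vartheta)$ be a product of spherical harmonics of degrees $k$ and $l$, with $l\leq1$ if $q=1$. By the Funk--Hecke formula in each variable, there are even functions $\kappa_{kl}$ such that
$$\int_\Gamma(2\cosh t-2\omega\cdot\omega')^{-\mu}\,Y(\omega')\,d\omega'=\kappa_{kl}(t)Y(\omega),\qquad t\neq0 .$$
As $t\downarrow0$ we have $\kappa_{kl}\sim ct^{-2-s}$ with $c>0$, and $\kappa_{00}-\kappa_{kl}=O(t^{-s})$. As $t\to\infty$ we have $\kappa_{kl}=O(e^{-\mu t})$.

Define $T_{kl}$ by $J(f(r)Y)=-r^{-1-s}(T_{kl}f)(r)Y$. Substituting $|x'|=re^t$, we see that $T_{kl}$ is a convolution operator in $\log r$. For $\re\gamma\in\mathcal I$ it satisfies $T_{kl}r^\gamma=\Lambda_{kl}(\gamma)r^\gamma$, where
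\begin{equation}\label{eq:symbol}
\Lambda_{kl}(\gamma)=2\int_0^\infty\big[\cosh(\sigma t)\,\kappa_{00}(t)-\cosh((\gamma+\sigma)t)\,\kappa_{kl}(t)\big]\,dt-a_0 .
\end{equation}
The functions $X\cdot\nu$, with $X$ a Killing field, are exactly the linear combinations of $\theta_i$, $\vartheta_j$ and $r\theta_i\vartheta_j$. So \eqref{eq:Kill} reads
\begin{equation}\label{eq:known}
\Lambda_{10}(0)=\Lambda_{01}(0)=\Lambda_{11}(1)=0 .
\end{equation}

\begin{proposition}[Nondegeneracy]\label{Prop:roots}
The following hold in the strip $\re\gamma\in\mathcal I$.
\begin{enumerate}
\item Each $\Lambda_{kl}$ is a function of $(\gamma+\sigma)^2$, with negative derivative at real values of this variable. In this variable it has at most one zero, which is real and simple.
\item $\Lambda_{00}(0)<0$.
\item There is $\delta\in(0,s/2)$ such that the only zeros of the functions $\Lambda_{kl}$ with $-2\delta\leq\re\gamma\leq1+2\delta$ are those in \eqref{eq:known}. These zeros are simple.
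\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: complex zeros.} For $t>0$, the generating function of the Gegenbauer polynomials gives
$$(2\cosh t-2w)^{-\mu}=\sum_{n\geq0}e^{-(\mu+n)t}C_n^\mu(w).$$
Since $\mu>(N-2)/2>0$, each $C_n^\mu$ is a nonnegative combination of the polynomials $C_j^{(N-2)/2}$ \cite[\S18.18]{NIST}. Thus $C_n^\mu(\omega\cdot\omega')$ is a positive semidefinite kernel on $S^{N-1}$, and hence on $\Gamma$. It follows that $\kappa_{kl}(t)=\sum_nb_ne^{-(\mu+n)t}$, where the $b_n$ are nonnegative and not all zero. With $\zeta=\gamma+\sigma$, formula \eqref{eq:symbol} becomes
$$\Lambda_{kl}(\gamma)=\Lambda_{kl}(-\sigma)-\sum_{n\geq0}\frac{2b_n}{\mu+n}\,\frac{\zeta^2}{(\mu+n)^2-\zeta^2}.$$
The imaginary part of the last fraction has the sign of $\im\zeta^2$, and the fraction has positive derivative for real $\zeta^2<\mu^2$. This proves (1).

\emph{Step 2: monotonicity in $k$ and $l$.} Let $I_\beta$ and $K_\beta$ be the modified Bessel functions, whose standard properties we take from \cite[Chapter 10]{NIST}. Put
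$$P_k(\tau)=I_{k+p/2-1}(c_1^2\tau),\qquad Q_l(\tau)=I_{l+q/2-1}(c_2^2\tau).$$
We write $A^{-\mu}$ as a constant times $\int_0^\infty\tau^{\mu-1}e^{-\tau A}d\tau$, with $A=\cosh t-\omega\cdot\omega'$. Then we use
$$\int_{S^{p-1}}e^{\tau\theta\cdot\theta'}Y_k(\theta')\,d\theta'=(2\pi)^{p/2}\tau^{1-p/2}I_{k+p/2-1}(\tau)Y_k(\theta)$$
and its analogue on $S^{q-1}$, which also holds for $q=1$. We obtain
$$\kappa_{kl}(t)=c_0\int_0^\infty\tau^{1+s/2}e^{-\tau\cosh t}P_kQ_l\,d\tau,$$
where $c_0>0$ does not depend on $k$ or $l$. Since $I_\beta>I_{\beta+1}>0$ for $\beta\geq-1/2$, the number $\Lambda_{kl}(\gamma)$ is strictly increasing in $k$ and in $l$ when $\gamma$ is real. In particular $\Lambda_{00}(0)<\Lambda_{10}(0)=0$, which is (2).

\emph{Step 3: the modes $(2,0)$ and $(0,2)$.} Monotonicity does not compare these modes with $(1,1)$. Since $K_\zeta(\tau)=\int_0^\infty e^{-\tau\cosh t}\cosh(\zeta t)\,dt$, for real $\gamma$ we have
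\begin{equation}\label{eq:Bessel}
\Lambda_{kl}(\gamma)+a_0=2c_0\int_0^\infty\tau^{1+s/2}\big[K_\sigma P_0Q_0-K_{\sigma+\gamma}P_kQ_l\big]\,d\tau .
\end{equation}
To exchange the integrals, add and subtract $\cosh(\sigma t)\kappa_{kl}$ in \eqref{eq:symbol}. Each of the two resulting double integrals is finite and has an integrand of one sign.

Now consider the positive function
$$G=\tau^{1+s/2}K_{\sigma+1}P_1Q_0=\tau^s\,(\tau^{\sigma+1}K_{\sigma+1})\,(\tau^{-p/2}P_1)\,(\tau^{1-q/2}Q_0).$$
It is $O(\tau^s)$ at zero. It is $O(\tau^{(s-1)/2})$ at infinity, where the exponential factors cancel because $c_1^2+c_2^2=1$. From $(\tau^{\beta}K_\beta)'=-\tau^\beta K_{\beta-1}$ and $(\tau^{-\beta}I_\beta)'=\tau^{-\beta}I_{\beta+1}$ we get
$$G'=\frac{sG}{\tau}-\tau^{1+s/2}\big[K_\sigma P_1Q_0-K_{\sigma+1}(c_1^2P_2Q_0+c_2^2P_1Q_1)\big].$$
As $0<s<1$, the function $G$ vanishes at both ends of $(0,\infty)$. Integrating and using \eqref{eq:Bessel}, we arrive at
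\begin{equation}\label{eq:key}
c_1^2\Lambda_{20}(1)+c_2^2\Lambda_{11}(1)-\Lambda_{10}(0)=2c_0\,s\int_0^\infty\frac{G}{\tau}\,d\tau>0 .
\end{equation}
By \eqref{eq:known} this says that $\Lambda_{20}(1)>0$. If $q\geq2$, exchanging the two factors gives $\Lambda_{02}(1)>0$.

\emph{Step 4: conclusion.} By Steps 2 and 3 there is a small $\delta>0$ such that $\Lambda_{kl}(1+2\delta)>0$ whenever $k\geq2$ or $l\geq2$. By (1), a zero of one of these functions is real and satisfies $|\gamma+\sigma|>1+2\delta+\sigma$. Again by (1), the zeros of $\Lambda_{10}$ and $\Lambda_{01}$ are $0$ and $-2\sigma$, those of $\Lambda_{11}$ are $1$ and $-1-2\sigma$, and all are simple. Finally, by (1) and (2), $\Lambda_{00}$ has at most two zeros. They satisfy $(\gamma+\sigma)^2<\sigma^2$, so they have negative real part. Decreasing $\delta$ if necessary, we obtain (3).
\end{proof}

From now on $\delta$ is fixed, and we set
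$$m(\rho)=\max\{\rho^{-1-\delta},\rho^{\delta}\}.$$

We next recall how $T=T_{kl}$ is inverted. Write $\Lambda=\Lambda_{kl}$ and $\hat f(\gamma)=\int_0^\infty f(r)r^{-\gamma-1}dr$. Say that a smooth $f$ \emph{has order} $b$ if $(r\partial_r)^jf=O(r^b)$ on $(0,\infty)$ for $j\leq2$. If moreover $b\in\mathcal I$, then $g=Tf$ is $O(r^b)$. If $f$ has every order in an open subinterval of $\mathcal I$, then $\hat g=\Lambda\hat f$ over that interval. Hence
\begin{equation}\label{eq:inv}
f(r)=\frac1{2\pi i}\int_{\re\gamma=b}\frac{\hat g(\gamma)}{\Lambda(\gamma)}\,r^\gamma\,d\gamma
\end{equation}
for each $b$ in the subinterval such that the line contains no zero of $\Lambda$. For $|\xi|\geq1$ we have
$$\re\Lambda(b+i\xi)-\Lambda(b)=2\int_0^\infty\cosh((b+\sigma)t)(1-\cos\xi t)\kappa_{kl}(t)\,dt\geq c|\xi|^{1+s}.$$
So \eqref{eq:inv} converges absolutely, and the line can be moved across any closed substrip on which $\hat g$ is holomorphic and bounded. This gives the following lemma at once.

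\begin{lemma}\label{Lem:Mellin}
Let $1-N<a<a'<b<1+s$, and suppose that $\Lambda$ has no zero with real part $a'$. Let $f$ vanish near $0$ and have order $b$, and let $Tf=O(r^a)$ as $r\to\infty$. Then, up to an error $O(r^{a'})$, $f$ is a linear combination of the functions $r^\gamma(\log r)^j$, where $\gamma$ is a zero of $\Lambda$ with $\re\gamma>a'$ and $j$ is less than its multiplicity.
\end{lemma}

\begin{lemma}[Liouville Theorem]\label{Lem:Liou}
Let $Jv=0$ on $\Sigma$ in the sense of distributions, and suppose that $\int_{\Sigma\cap B_\rho}|v|\leq C\rho^Nm(\rho)$ for all $\rho>0$. Then $v=X\cdot\nu$ for some Killing field $X$.
\end{lemma}

\begin{proof}
Let $f$ be the coefficient of $v$ along $Y$, mollified in the variable $\log r$. Then $Tf=0$ and $(r\partial_r)^jf=O(r^{-\delta}+r^{1+\delta})$. Using a cutoff, write $f=f_0+f_\infty$, where $f_0$ vanishes for large $r$ and $f_\infty$ for small $r$. Then $f_0$ has every order $b\leq-\delta$, and $f_\infty$ has every order $b\geq1+\delta$.

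The function $g=Tf_\infty=-Tf_0$ is therefore $O(r^b)$ for $b$ near either end of $\mathcal I$. So $\hat g$ is holomorphic for $\re\gamma\in\mathcal I$ and bounded on closed substrips. We apply \eqref{eq:inv} to $f_\infty$ with $b=1+2\delta$ and to $f_0$ with $b=-2\delta$. Adding the results, we see that $f$ is the sum of the residues of $\hat g\,r^\gamma/\Lambda$ between these two lines.

By Proposition \ref{Prop:roots}, $f$ is constant in the modes $(1,0)$ and $(0,1)$, a multiple of $r$ in the mode $(1,1)$, and zero in all other modes. It remains to remove the mollification.
\end{proof}

\section{Gap Theorem for Nonlocal Lawson Cones}\label{Sec:Gap}

We measure the distance from a set to the family of moved cones. Put
\begin{gather*}
d_R(E,F)=R^{-N}|(E\triangle F)\cap B_R|,\qquad \M_R=\{A\C+b: A\in O(N),\ |b|\leq R/4\},\\
e(E,R)=\min_{\C'\in\M_R}d_R(E,\C').
\end{gather*}

\begin{lemma}\label{Lem:cones}
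If $\C',\C''\in\M_{2R}$, there is a rigid motion $h$ with $h\C'=\C''$ and $|h-\mathrm{id}|\leq CR\,d_R(\C',\C'')$ on $B_R$. Consequently, for all $\rho>0$,
$$d_{\rho R}(\C',\C'')\leq C\max\{1,\rho^{-1}\}\,d_R(\C',\C'').$$
\end{lemma}

\begin{proof}
We may take $R=1$. The family $\M_2$ is compact, and two of its members which agree in $B_1$ are equal. So it suffices to consider nearby cones. Then $\C''=\exp(X)\C'$, where $X$ is small and lies in a complement of the Killing fields tangent to $\partial\C'$. On this complement, the $L^1$ norm of the normal component of $X$ over an annulus around the vertex is a norm. Hence $d_1(\C',\C'')\geq c|X|$, which proves the first claim. The second follows from \eqref{eq:tube}, because $h-\mathrm{id}$ is affine.
\end{proof}

\begin{proposition}\label{Prop:comp}
Let $E_j\to\C$ smoothly, and suppose that $H_{E_j}=0$ in each annulus for large $j$. Put $\e_j=e(E_j,1)$, and suppose that, for some $\rho_j\to0$,
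\begin{equation}\label{eq:bal}
e(E_j,\rho)\leq2\e_j\,m(\rho)\qquad\text{for all }\rho\geq\rho_j .
\end{equation}
Then $\e_j=0$ for all large $j$.
\end{proposition}

\begin{proof}
Clearly $\e_j\to0$. Suppose that $\e_j>0$ along a subsequence.

\emph{Step 1: normalization.} Let $\C_{j,i}$ realize $e(E_j,2^i)$. For $2^i\geq\rho_j$, the triangle inequality gives $d_{2^i}(\C_{j,i},\C_{j,i+1})\leq C\e_jm(2^i)$. We add these estimates by means of Lemma \ref{Lem:cones}. The sums which occur are
$$\sum_{0\leq n\leq i}2^{n\delta}\quad\text{if }i\geq0,\qquad\qquad\sum_{i\leq n\leq0}2^{n-i}2^{-n(1+\delta)}\quad\text{if }i<0,$$
and both are at most $Cm(2^i)$. Hence $d_{2^i}(E_j,\C_{j,0})\leq C\e_jm(2^i)$.

We can write $\C_{j,0}=g_j\C$ with rigid motions $g_j\to\mathrm{id}$. The sets $F_j=g_j^{-1}E_j$ still converge smoothly to $\C$, and for some $\rho_j'\to0$
\begin{equation}\label{eq:growth}
|(F_j\triangle\C)\cap B_\rho|\leq C\e_j\rho^Nm(\rho)\qquad\text{for all }\rho\geq\rho_j' .
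\end{equation}

\emph{Step 2: linearization.} Write $F_j=\C_{u_j}$ on annuli exhausting $\R^N\setminus\{0\}$, and put $v_j=u_j/\e_j$. By \eqref{eq:growth} the $v_j$ are bounded in $L^1_{loc}(\Sigma)$. By \eqref{eq:int} we have $\|u_j\|_{C^2(S)}^2=o(\e_j)$ on each compact set $S$.

We divide \eqref{eq:exp} by $\e_j$. The integrand vanishes in a fixed neighbourhood of $\tilde x$, so the integral term stays bounded, by \eqref{eq:growth} and $\delta<s$. Hence $J(\eta v_j)$ is locally bounded in the interior of $\{\eta=1\}$. By \eqref{eq:ell}, a subsequence of $v_j$ converges in $L^1_{loc}(\Sigma)$ to some $v$, and $\int_{\Sigma\cap B_\rho}|v|\leq C\rho^Nm(\rho)$.

On annuli, the measures $\e_j^{-1}(\chi_{F_j}-\chi_{\C_{\eta u_j}})\,dx$ converge weakly to $(1-\eta)v$ times the surface measure of $\Sigma$. By \eqref{eq:growth}, small neighbourhoods of $0$ and of $\infty$ contribute arbitrarily little to the integral in the limit. Thus \eqref{eq:exp} passes to the limit and gives $Jv=0$. By Lemma \ref{Lem:Liou}, $v=X\cdot\nu$ for a Killing field $X$.

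\emph{Step 3: contradiction.} On annuli, $\exp(\e_jX)\C$ is bounded by the normal graph of $\e_jv+O(\e_j^2)$. In a fixed small ball $B_\rho$ we use \eqref{eq:tube} and \eqref{eq:growth} instead. This gives
$$\limsup_{j\to\infty}\ \e_j^{-1}\big|\big(F_j\triangle\exp(\e_jX)\C\big)\cap B_2\big|\leq C\rho^{N-1-\delta}.$$
Since $\rho$ is arbitrary, $d_1(E_j,g_j\exp(\e_jX)\C)=o(\e_j)$. The cone $g_j\exp(\e_jX)\C$ lies in $\M_1$ for large $j$, and this contradicts the definition of $\e_j$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{Thm:Gap}.}
If the theorem fails, there are cones $E_j\to\C$ smoothly, with $H_{E_j}=0$ away from the origin, which are not rotations of $\C$. In the second case the smooth convergence comes from (M2). For a cone, $e(E_j,\rho)$ does not depend on $\rho$, so \eqref{eq:bal} holds. By Proposition \ref{Prop:comp}, for large $j$ the cone $E_j$ agrees in $B_1$ with a member of $\M_1$. The vertex of this member is a singular point of $\partial E_j$, so it is the origin. Hence $E_j$ is a rotation of $\C$, a contradiction.
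\hfill$\Box$
\medskip

\noindent{\bf Proof of Corollary \ref{cor:tangent}.}
The tangent cones form the limit set of the continuous precompact curve $R\mapsto R^{-1}E$ in $L^1_{loc}$, so they form a connected set. By (M1) and Theorem \ref{Thm:Gap}, the rotations of $\C$ are open and closed in this set. Hence every tangent cone is a rotation of $\C$.

For $\lambda>0$ put
$$\omega_\lambda(R)=R^\delta+\lambda R^{-1-\delta},\qquad\Theta_\lambda=\sup_{R>0}\frac{e(E,R)}{\omega_\lambda(R)}.$$
Since $e\leq|B_1|$, the number $\Theta_\lambda$ is finite. Suppose that $\Theta_{\lambda_j}\to\infty$ for some $\lambda_j\to0$, and choose $R_j$ at which the quotient is at least $\Theta_{\lambda_j}/2$. Then $R_j\to0$ and $e(E,R_j)>0$. Since $\omega_\lambda(\rho R)\leq m(\rho)\omega_\lambda(R)$, the sets $R_j^{-1}E$ satisfy \eqref{eq:bal}. After a rotation, a subsequence converges smoothly to $\C$ by (M2). This contradicts Proposition \ref{Prop:comp}.

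So $\Theta_\lambda$ is bounded, and $e(E,R)\leq CR^\delta$. By Lemma \ref{Lem:cones}, optimal cones at the radii $2^{-i}$ and $2^{-i-1}$ differ by a rigid motion whose linear part is $\mathrm{id}+O(2^{-i\delta})$. These cones, translated to the origin, therefore converge. Their limit is the only possible tangent cone.
\hfill$\Box$

\section{Symmetry of Entire Solutions}\label{Sec:Sym}

We first find the centre of symmetry.

\begin{lemma}\label{Lem:decay}
Let $E$ be as in Theorem \ref{Thm:Sym}. After a translation, $E=\C_u$ outside a ball, where $r^k|\nabla^ku|=O(r^{-\delta/2})$ for every $k$. Moreover, if $u=O(r^b)$ for some $b<0$, then $r^k|\nabla^ku|=O(r^{b+\e})$ for all $k$ and all $\e>0$.
\end{lemma}

\begin{proof}
Every sequence $R_j^{-1}E$ with $R_j\to\infty$ has a subsequence which, after a rotation, converges smoothly to $\C$. In the first case this is part of the hypothesis. In the second it follows from the connectedness argument above, applied to blow-downs.

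We now use the weights $R^{-1-\delta}+\lambda R^\delta$ and take the supremum over $R\geq1$. If it were unbounded as $\lambda\to0$, the almost maximizing radii would tend to infinity. We would then contradict Proposition \ref{Prop:comp} as before, with $\rho_j=1/R_j$. Therefore $e(E,R)\leq CR^{-1-\delta}$ for $R\geq1$.

Let $\C_i$ realize $e(E,2^i)$. By Lemma \ref{Lem:cones}, $\C_{i+1}=h_i\C_i$ with $|h_i-\mathrm{id}|\leq C2^{-i\delta}$ on $B_{2^i}$. So the cones $\C_i$ and their vertices converge. Their limit $\C_\infty$ satisfies
$$d_{2^i}(E,\C_\infty)\leq C\sum_{n\geq i}2^{n-i}2^{-n(1+\delta)}\leq C2^{-i(1+\delta)}.$$
Since $\C$ is a blow-down of $E$, the cone $\C_\infty$ is a translate of $\C$. We translate so that $\C_\infty=\C$. Then $R^{-1}E\to\C$ smoothly, and $E=\C_u$ outside a ball.

On a fixed annulus, the functions $R^{-1}u(R\,\cdot)$ are bounded in every $C^{k'}$ and are $O(R^{-1-\delta})$ in $L^1$. They are $O(R^{b-1})$ in $L^1$ if $u=O(r^b)$. Both claims now follow from \eqref{eq:int}.
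\end{proof}

\noindent{\bf Proof of Theorem \ref{Thm:Sym}.}
We normalize $E$ by Lemma \ref{Lem:decay}. For $t>0$ let $\Pi_t=\{y_1>t\}$, let $x^t$ be the reflection of $x$ in $\partial\Pi_t$, and put
$$D_t=\{x\in\Pi_t:x\in E,\ x^t\notin E\},\qquad D_t'=\{x\in\Pi_t:x\notin E,\ x^t\in E\}.$$
We shall show that $|D_t|=0$ for every $t>0$. Letting $t\to0$, and repeating the argument with $-y_1$, we find that $E$ is symmetric about $\{y_1=0\}$. The same proof applies to every direction in $\R^p$ and, with $E^c$ in place of $E$, to every direction in $\R^q$. These reflections generate $O(p)\times O(q)$.

\emph{Step 1: reflection near infinity.} Near $\Sigma$, the signed distance from $\partial\C$ is $c_2|y|-c_1|z|$. We extend $u$ to be constant along the normals and cut it off in a conical neighbourhood of $\Sigma$. The resulting function $w$ satisfies $|w|+r|\nabla w|\to0$ at infinity. Outside a ball we then have
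$$E=\{\Psi<0\},\qquad\Psi=c_2^2|y|^2-(c_1|z|+w)^2,\qquad\partial_{y_1}\Psi=2c_2^2y_1+o(1).$$
If $x\in\overline E\cap\Pi_t$ and $|x|$ is large, then $|z|$ is large. So the whole segment from $x^t$ to $x$ is far from the origin, and
$$\Psi(x)-\Psi(x^t)=(2c_2^2t+o(1))\,|x-x^t| .$$
Hence for each $t_0>0$ there is $R(t_0)$ such that
\begin{equation}\label{eq:far}
t\geq t_0,\quad x\in\overline E\cap\Pi_t,\quad|x|\geq R(t_0)\qquad\Longrightarrow\qquad\Psi(x^t)<0 .
\end{equation}
In particular $D_t\subset B_{R(t_0)}$ for $t\geq t_0$. Applying \eqref{eq:far} at a distant point of $\partial E\cap\Pi_t$, we also see that $|D_t'|>0$. Note finally that
$$W_t(x,x'):=W(x-x')-W(x^t-x')>0\qquad\text{for }x,x'\in\Pi_t .$$

\emph{Step 2: minimizers.} Let $E^*$ be obtained from $E$ by removing $D_t$ and adding its mirror image. The two sets agree outside a ball $B$ centred on $\partial\Pi_t$. In the definition of $\Per_s$, group each point of $\Pi_t$ with its reflection. Only the pairs with one point in $D_t$ and the other in $D_t'$ change their contribution, and
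$$\Per_s(E;B)-\Per_s(E^*;B)=2\int_{D_t}\int_{D_t'}W_t(x,x')\,dx'\,dx .$$
Since $E$ is a minimizer and $|D_t'|>0$, it follows that $|D_t|=0$.

\emph{Step 3: smooth solutions.} By \eqref{eq:far}, $D_t$ is empty for large $t$. Let $t$ be the infimum of the positive numbers beyond which all these sets are empty, and suppose that $t>0$. By continuity, the reflection of $E\cap\Pi_t$ lies in $\overline E$. Being open, it lies in $E$, so $D_t=\emptyset$.

There are thus $t_j\uparrow t$ and $x_j\in D_{t_j}$. By \eqref{eq:far} we may assume that $x_j\to x$. Then $x\in\overline E$ and $x^t\notin E$.

Suppose first that $x\in\Pi_t$. Since $D_t=\emptyset$, both $x$ and $x^t$ lie on $\partial E$. This gives the contradiction
$$0=H_E(x)-H_E(x^t)=2\int_{D_t'}W_t(x,x')\,dx'>0 .$$

Suppose next that $x\in\partial\Pi_t$, so that $x\in\partial E$. The $y_1$-component of the outer normal at $x$ is nonnegative because $D_t=\emptyset$, and nonpositive because $x_j\in D_{t_j}$. So $\partial_{y_1}$ is tangent to $\partial E$ at $x$. We use the formula for tangential derivatives of $H_E$ from \cite{CFSW,CFMN}. It applies to unbounded sets as well, since the distant part of the integral is smooth in $x$. It gives
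\begin{align*}
0=\partial_{y_1}H_E(x)&=(N+s)\ \pv\int_{\R^N}(\chi_{E^c}-\chi_E)(x')\frac{y_1'-t}{|x'-x|^{N+s+2}}\,dx'\\
&=2(N+s)\int_{D_t'}\frac{y_1'-t}{|x'-x|^{N+s+2}}\,dx'>0,
\end{align*}
which is again a contradiction. Hence $D_t=\emptyset$ for all $t>0$.
\hfill$\Box$

\section{Classification of Entire Minimizers}\label{Sec:Class}

In the classical setting, symmetry reduces the problem to an ordinary differential equation. Here the reduced equation is still nonlocal, and we use instead the following criterion for two minimizers to be ordered.

\begin{lemma}\label{Lem:order}
Let $E,F$ be entire minimizers with $|(F\setminus E)\cap B_R|=o(R^s)$ as $R\to\infty$. Then $F\subset E$ or $E\subset F$.
\end{lemma}

\begin{proof}
Let $D=F\setminus E$ and $U=D\cap B_R$, and note that $L(U,U^c)<\infty$. Comparing $E$ with $E\cup U$, and $F$ with $F\setminus U$, we get
$$L(U,E)\leq L(U,E^c\setminus U),\qquad L(U,F^c)\leq L(U,F\setminus U).$$
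We add these inequalities and cancel the terms $L(U,E\cap F)$ and $L(U,E^c\cap F^c)$. What remains is
$$L(D\cap B_R,E\setminus F)\leq L(D\cap B_R,D\setminus B_R).$$
The average of the right hand side over $R\in[\rho,2\rho]$ is at most
$$\int_{D\cap B_{2\rho}}\int_{\R^N}\min\Big\{1,\frac{|x-x'|}{\rho}\Big\}W(x-x')\,dx'\,dx\leq C\rho^{-s}|D\cap B_{2\rho}|,$$
which tends to zero as $\rho\to\infty$. Hence $L(F\setminus E,E\setminus F)=0$.
\end{proof}

For the rest of the paper we assume that $\C$ is a minimizer. For radial $f\in C_c^\infty(\Sigma)$, Plancherel's theorem gives
$$0\leq-\int_\Sigma fJf=\frac{|\Gamma|}{2\pi}\int_\R\Lambda_{00}(-\sigma+i\xi)\,|\hat f(-\sigma+i\xi)|^2\,d\xi .$$
Concentrating $\hat f$ at $\xi=0$, we find that $\Lambda_{00}(-\sigma)\geq0$. By Proposition \ref{Prop:roots}, $\Lambda_{00}$ therefore has exactly two zeros counted with multiplicity. They are real, and we denote them by $\gamma_-\leq\gamma_+<0$.

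\begin{lemma}\label{Lem:asym}
Let $E$ be an entire minimizer with blow-down $\C$, normalized as in Lemma \ref{Lem:decay}, so that $u=u(r)$ by the proof of Theorem \ref{Thm:Sym}. If $E\neq\C$, then
$$u(r)=(A+o(1))\,r^\gamma(\log r)^j\qquad\text{as }r\to\infty,$$
for some $A\neq0$, $\gamma\in\{\gamma_-,\gamma_+\}$ and $j\in\{0,1\}$.
\end{lemma}

\begin{proof}
\emph{Step 1: the equation at infinity.} Let $R_0$ be large. Let $\tilde u$ be the product of $u$ with a radial cutoff, with values in $[0,1]$, which vanishes for $r\leq R_0$ and equals $1$ for $r\geq2R_0$. The function $\chi_E-\chi_{\C_{\tilde u}}$ has compact support, and we call its integral $V$.

Suppose that $r^k|\nabla^ku|=O(r^b)$ for $k\leq2$, where $1-N<b<0$. We apply Lemma \ref{Lem:exp} at the scale $R=|x|$, with $\eta=1$ for $R/2\leq r\leq2R$. After scaling, the right hand side of \eqref{eq:exp} is $O(R^{2b-2-s})$. In the integral we write
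$$\chi_E-\chi_{\C_{\eta u}}=(\chi_E-\chi_{\C_{\tilde u}})+(\chi_{\C_{\tilde u}}-\chi_{\C_{\eta u}}).$$
The first term contributes $(V+o(1))R^{-N-s}$. On the support of $1-\eta$ we have $|x-x'|\geq c\max\{R,|x'|\}$. So, in normal coordinates, the second term contributes
$$\int_\Sigma((1-\eta)\tilde u)(x')\,W(x-x')\big[1+O(|x'|^{b-1}+R^{b-1})\big]\,dx' .$$
The main part of this integral is $J((1-\eta)\tilde u)(x)$. Altogether, as $R\to\infty$,
\begin{equation}\label{eq:Ju}
J\tilde u=-\Big[V+o(1)+O\Big(\int_{R_0}^R\rho^{2b+N-3}\,d\rho\Big)\Big]R^{-N-s}+O(R^{2b-2-s}),
\end{equation}
where the constants in the $O$ terms do not depend on $R_0$.

\emph{Step 2: iteration.} By \eqref{eq:Ju}, $T_{00}\tilde u=O(r^a)$ at infinity for every $a>\max\{2b-1,1-N\}$, and we apply Lemma \ref{Lem:Mellin}. If the linear combination obtained there is not zero, its leading term gives the assertion. Otherwise, by the last part of Lemma \ref{Lem:decay}, we may replace $b$ by any number larger than $\max\{2b-1,1-N\}$. We start from $b=-\delta/2$ and repeat. Either the assertion holds, or we can take $b=1-N+\e$ with $\e>0$ arbitrarily small.

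\emph{Step 3: excluding fast decay.} In the latter case $|(E\triangle\C)\cap B_R|=O(R^\e)$. By Lemma \ref{Lem:order}, $E$ and $\C$ are ordered. Suppose that $E\supsetneq\C$; in the other case all signs are reversed. Then $\tilde u\geq0$, and $V\geq|(E\setminus\C)\cap B_{R_0}|$ is bounded below by a positive constant for large $R_0$. The integral in \eqref{eq:Ju} is at most $CR_0^{2\e-N}$, and the last term is $o(R^{-N-s})$. Fixing $R_0$ large, we find $R_1$ such that
$$J\tilde u<0\qquad\text{for }r\geq R_1 .$$

Let $f=1-(r/R_1)^{\gamma_+}$. Since $Jr^{\gamma_+}=0$, we have $\mathcal Lf=a_0r^{-1-s}(r/R_1)^{\gamma_+}>0$. Let $\psi$ be smooth and convex, zero on $(-\infty,0]$ and positive on $(0,\infty)$. Then $\varphi=\psi(f)$ is bounded and nonnegative, and it is positive exactly for $r>R_1$. By convexity, $J\varphi\geq\mathcal L\varphi\geq\psi'(f)\mathcal Lf\geq0$. Therefore
$$0>\int_\Sigma\varphi\,J\tilde u=\int_\Sigma\tilde u\,J\varphi\geq0 .$$
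The symmetry of $J$ may be used here because $\varphi$ has order $0$, $\tilde u$ has order $b$, both vanish near the vertex, and $r^{b-1-s}$ is integrable at infinity on $\Sigma$. This contradiction proves the lemma.
\end{proof}

\noindent{\bf Proof of Theorem \ref{Thm:Class}.}
\emph{Uniqueness.} Let $E\neq\C$ be as in Lemma \ref{Lem:asym}. If $A>0$, then $\C\setminus E$ is bounded and $|E\setminus\C|>0$, so $E\supset\C$ by Lemma \ref{Lem:order}. Likewise $E\subset\C$ if $A<0$.

Let $E$ and $F$ be two such minimizers containing $\C$, with graph functions $u_E$ and $u_F$. By Lemma \ref{Lem:asym}, $u_E/u_F$ has a limit $\ell\in[0,\infty]$ at infinity. The graph function of $\lambda F$ is
$$\lambda u_F(r/\lambda)=(\lambda^{1-\gamma}+o(1))\,u_F(r),$$
where $\gamma<0$ is the exponent of $F$. Lemma \ref{Lem:order} then shows that
$$\lambda F\subset E\quad\text{if }\lambda^{1-\gamma}<\ell,\qquad\qquad E\subset\lambda F\quad\text{if }\lambda^{1-\gamma}>\ell .$$
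If $\ell=\infty$, then $F\subset\lambda^{-1}E$ for all $\lambda$. Letting $\lambda\to\infty$ gives $F\subset\C$, which is false. Exchanging $E$ and $F$ excludes $\ell=0$. Letting $\lambda^{1-\gamma}\to\ell$ from both sides, we conclude that $E$ is a dilate of $F$. The minimizers contained in $\C$ are treated in the same way.

\emph{Existence.} Fix $x_1\notin\overline\C$ with $|x_1|=2$. Let $E_j$ minimize $\Per_s$ in $B_1$ with exterior datum $\C\cup B_{1/j}(x_1)$. We have
$$\Per_s(E_j\cup\C;B_1)+\Per_s(E_j\cap\C;B_1)\leq\Per_s(E_j;B_1)+\Per_s(\C;B_1).$$
Since $\C$ is a minimizer, $E_j\cup\C$ is a minimizer too, and we may assume that $E_j\supset\C$.

Any limit of the $E_j$ minimizes in $B_1$ with exterior datum $\C$. It has the same energy as $\C$, so it is an entire minimizer, and it equals $\C$ by (M3). Also by (M3), the origin is an interior point of $E_j$. Hence the distances $\ell_j=\dist(0,\partial E_j)$ are positive and tend to zero.

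By (M1), a subsequence of $\ell_j^{-1}E_j$ converges to an entire minimizer $E_+\supset\C\cup B_1$ with a boundary point on the unit sphere. Every blow-down of $E_+$ contains $\C$ and, by the density estimates, has the origin on its boundary. So it equals $\C$ by (M3).

Let $E_+-x_0$ be the normalized translate given by Lemma \ref{Lem:decay}. It contains $\C-x_0$ and its graph function tends to zero, so $x_0\cdot\nu\geq0$ on $\Sigma$. This forces $x_0=0$. Thus $E_+$ is invariant under $O(p)\times O(q)$. The same construction applied to $\C^c$ gives the complement of $E_-$.
\hfill$\Box$

\end{document}
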